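\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\newtheorem{rem}[thm]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}

\title{Sharp Knots That Are Not Strongly Quasi-Positive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A link type in the standard contact 3-sphere is now known to be strongly quasi-positive exactly when it realizes the Bennequin bound. We show that this fails in other tight contact manifolds, even in the absence of Giroux torsion. There are Stein fillable hyperbolic integer homology spheres containing knot types that realize the bound but have no representative bounding a Legendrian ribbon. We also give a necessary and sufficient condition, in terms of one kind of embedded solid torus, for the two properties to agree in a given closed tight contact manifold. The condition holds for all tight lens spaces and fails for the standard 3-torus.
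\end{abstract}
\maketitle

\section{Introduction}

A link $T$ transverse to a tight contact structure on a closed 3-manifold satisfies
\[
sl(T,\Sigma)\leq -\chi(\Sigma)
\]
for each of its Seifert surfaces $\Sigma$. This is due to Bennequin \cite{Ben} for $S^3$ and to Eliashberg \cite{El} in general. There is one evident source of equality, the ribbon of a Legendrian graph. In $S^3$ ribbons are Rudolph's quasi-positive surfaces \cite{BI}, and in any contact manifold their boundaries are the closures of strongly quasi-positive braids in supporting open books \cite{Hay}.

It has long been asked whether equality has any other source. Hedden \cite{Hed} showed that it does not for fibered knots in $S^3$. Etnyre and Van Horn-Morris \cite{EV} treated fibered links in all tight contact manifolds, and found that the only other source is Giroux torsion. The question for arbitrary links in general manifolds was raised by Baykur, Etnyre, Hedden, Kawamuro and Van Horn-Morris \cite{BEHKV}. Ito and Kawamuro conjectured that there is no other source \cite[Conjecture $2'$]{IK}, and proved this for certain braids with large fractional Dehn twist coefficient. Very recently Iida and Suzuki \cite{IS} proved it for all link types in $S^3$. Our goal is to settle the question for link types in general tight contact manifolds.

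\subsection{Sharpness without quasi-positivity}
Let $(M,\xi)$ be closed and tight. We call a Seifert surface \emph{sharp} if it is smoothly isotopic to one with positively transverse boundary and $sl=-\chi$. We call it \emph{quasi-positive} if it is smoothly isotopic to the ribbon of a Legendrian graph. Given an oriented link $L$ and a class $a\in H_2(M,L)$ of Seifert surfaces, we say that $(L,a)$ \emph{realizes the Bennequin bound} if $a$ contains a sharp surface, and is \emph{strongly quasi-positive} if $a$ contains a quasi-positive one. In a homology sphere there is only one such class and we omit it.

These are properties of the smooth link type. Asking whether the first implies the second is therefore the weakest form of the question, since one is free to change the transverse representative. Even this form has a negative answer.

\begin{thm}\label{main}
There are infinitely many closed hyperbolic integer homology spheres $Y$, each with a Stein fillable contact structure $\zeta$ and a knot type $K$, such that
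\begin{enumerate}
\item $K$ has a transverse representative with $sl=2g(K)-1$, and
\item $K$ is not strongly quasi-positive in $(Y,\zeta)$.
\end{enumerate}
The standard Stein fillable 3-torus also contains a knot with a class $(K,a)$ that realizes the Bennequin bound and is not strongly quasi-positive.
\end{thm}

The manifolds $Y$ contain no incompressible tori. So, in contrast with the fibered case, Giroux torsion does not account for the failure.

\subsection{The manifolds in which sharpness suffices}
Consider the contact form
\[
\alpha_0=\cos s\,dt+\sin s\,d\theta
\]
on $\R^2\times S^1$. Let $D$ be the rectangle $[-\frac\pi2,\frac{5\pi}2]\times[-\epsilon,\epsilon]$ with its corners slightly rounded, and let $W=D\times S^1$. The annulus $Z=W\cap\{t=0\}$ is tangent to the contact planes along three circles, with signs $+,-,+$. Up to isotopy rel boundary there are four other tight contact structures on $W$ that agree with $\ker\alpha_0$ near $\partial W$.

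\begin{Def}
A \emph{zigzag} in $(M,\xi)$ is a contact embedding of $W$, for some $\epsilon>0$. Its four \emph{resolutions} are the contact structures on $M$ obtained by replacing $\xi|_W$ with one of the four other tight structures.
\end{Def}

\begin{thm}\label{criterion}
For a closed tight contact 3-manifold $(M,\xi)$ the following are equivalent.
\begin{enumerate}
\item Every sharp Seifert surface is quasi-positive.
\item Every knot $(K,a)$ that realizes the Bennequin bound is strongly quasi-positive.
\item Every zigzag in $(M,\xi)$ has a resolution isotopic to $\xi$.
\end{enumerate}
\end{thm}

Condition (3) does not mention knots, and it can be tested with the Ozsv\'ath--Szab\'o invariant $c^+(\xi)\in HF^+(-M;\Z/2)$. This is how we prove Theorem~\ref{main}. It also shows what remains true in general.

\begin{thm}\label{survives}
If $c^+(\xi)\neq0$, then every Seifert surface that is sharp for $\xi$ is quasi-positive for some contact structure $\xi'$ on $M$ with $c^+(\xi')\neq 0$.
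\end{thm}

\begin{cor}\label{indep}
Suppose that the non-zero invariants of the different isotopy classes of contact structures on $M$ are linearly independent. Then the conditions of Theorem~\ref{criterion} hold for every $\xi$ with $c^+(\xi)\neq0$. In particular, they hold for every tight contact structure on a lens space or on $\#_n S^1\times S^2$.
\end{cor}

For $S^3$ this recovers the theorem of Iida and Suzuki. Their paper also works with convex surfaces and sutured Floer homology, and we claim no novelty in that case.

Our starting point is the main idea of \cite{EV}: sharpness forces the negative region of a convex Seifert surface to be a union of annuli, and one should try to remove them. For a fiber this is done with bypasses supplied by the monodromy. For a general surface there may be no such bypass, but each annulus can be placed in a zigzag and removed by a resolution. This gives $(3)\Rightarrow(1)$. The main work is the converse. From a zigzag we build a sharp knot so that any ribbon it bounds determines the contact structure outside the zigzag and rules out the original structure inside. Two further ingredients are borrowed. Knotting the bands of a surface in order to control all Seifert surfaces of its boundary is an old device, see for example \cite{Wh}. The linear relation among contact invariants is due to Honda, Kazez and Mati\'c \cite{HKM2}, and was applied to the 3-torus by Massot \cite{Ma}.

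\begin{rem}
The knots we construct are satellites of large genus. We do not produce hyperbolic examples, and we make no claim about whether our knots bound complex curves in a Stein filling.
\end{rem}

\section{Background and notation.}

All 3-manifolds are connected and oriented, and contact structures are positive and cooriented. A Seifert surface is compact and oriented and has no closed components. We use the basic results of convex surface theory freely \cite{Gi91,Ho1}: the characteristic foliation determines the germ of the contact structure, Giroux flexibility, and Legendrian realization. In this section $\xi$ is tight.

\begin{lem}\label{minimal}
Let $\Sigma$ be sharp, and let $F$ be a compact oriented embedded surface without sphere components that has the same boundary as $\Sigma$ and is homologous to it. Then $\chi(F)\leq\chi(\Sigma)$. If equality holds and $F$ is a Seifert surface, then $F$ is incompressible in the complement of its boundary.
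\end{lem}

\begin{proof}
The self-linking number depends only on the homology class of the surface. Adding Eliashberg's inequalities \cite{El} for the components of $F$, closed or not, gives $-\chi(\Sigma)=sl\leq-\chi(F)$. Compressing a Seifert surface raises $\chi$ by two and creates no sphere.
\end{proof}

\begin{lem}\label{ribbons}
\begin{enumerate}
\item Let $R$ be quasi-positive, and let $G$ be a graph in its interior, without univalent vertices, such that every component of $R\setminus G$ meets $\partial R$. Then some contact structure isotopic to $\xi$ is positively tangent to $R$ at all points of $G$.
\item The union of a sharp surface $\Sigma$ and a small disjoint disk is sharp. Given any arc that meets $\Sigma$ only in its ends, which lie on $\partial\Sigma$, one can attach a band along the arc so that the result is oriented and sharp.
\end{enumerate}
\end{lem}

\begin{proof}
A ribbon is the positive region of the convex boundary of its own thickening, and $G$ is non-isolating there. So $G$ can be made Legendrian with no twisting along any edge, which gives (1). For (2), the disk is the ribbon of a point. For the band, make the arc Legendrian and attach its ribbon. This raises both $sl$ and $-\chi$ by one.
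\end{proof}

A multicurve $\Gamma$ in the interior of $\Sigma$ \emph{divides} the characteristic foliation if it splits $\Sigma$ into regions $\Sigma_\pm$ and the foliation is directed by a vector field that has positive divergence on $\Sigma_+$, has negative divergence on $\Sigma_-$, and crosses $\Gamma$ transversely from $\Sigma_+$ to $\Sigma_-$. We say $\Sigma$ is \emph{of type $k$} if its boundary is positively transverse and its foliation is divided so that $\Sigma_-$ consists of a collar of $\partial\Sigma$, foliated by arcs, and $k$ annuli in the interior. On such a surface flexibility holds away from the collar: any foliation that is divided by $\Gamma$ and is unchanged on the collar can be realized by an isotopy \cite[Section 2]{EV}.

\begin{lem}[Etnyre and Van Horn-Morris, \cite{EV}]\label{annuli}
Every sharp surface is isotopic to a surface of type $k$ for some $k\geq0$. A surface of type $0$ is quasi-positive.
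\end{lem}

\begin{proof}[Sketch of proof]
This is the first step of the main argument in \cite[Section 3]{EV}, and it does not use a fibration. If $e_-$ and $h_-$ count the negative elliptic and hyperbolic points, then $sl+\chi=2(e_--h_-)$. Tightness allows all negative elliptic points to be cancelled, and then sharpness gives $h_-=0$. Make the foliation Morse--Smale, and let $\Sigma_-$ be a neighborhood of $\partial \Sigma$ and the attracting closed leaves. If $k=0$, Legendrian realize a spine in $\Sigma_+$.
\end{proof}

We now describe the model $W$. The torus $\partial W$ is tangent to the contact planes along six circles of alternating sign. They lie over the points $p_i=(i\pi,\epsilon)$ and $q_i=(i\pi,-\epsilon)$ of $\partial D$, for $i=0,1,2$. Each of the six annuli between them is foliated by arcs joining its two boundary circles. Thus $\partial W$ is convex, and its dividing curves are the cores of these annuli. There are five ways to join the six points by disjoint chords in $D$:
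\begin{gather*}
\Gamma_0=\{p_0q_0,\ p_1q_1,\ p_2q_2\},\\
\Gamma_1=\{p_0p_1,\ q_1q_2,\ q_0p_2\},\qquad \Gamma_2=\{p_1p_2,\ q_0q_1,\ p_0q_2\},\\
\Gamma_3=\{p_0p_1,\ q_0q_1,\ p_2q_2\},\qquad \Gamma_4=\{p_1p_2,\ q_1q_2,\ p_0q_0\}.
\end{gather*}

\begin{thm}[Giroux \cite{Gi01}; Honda \cite{Ho1,Ho2}]\label{five}
For each $j$ there is a tight $S^1$-invariant contact structure $\eta_j=\ker(u\,d\theta+\beta)$ on $W$, where $u$ and $\beta$ are a function and a 1-form on $D$, which equals $\ker\alpha_0$ near $\partial W$ and for which $u$ vanishes transversely exactly along $\Gamma_j$. Every tight contact structure on $W$ that equals $\ker\alpha_0$ near $\partial W$ is isotopic rel boundary to one of the $\eta_j$.
\end{thm}

We take $\eta_0=\ker\alpha_0$. Given a zigzag in $(M,\xi)$, we write $\xi_j$ for the structure obtained by using $\eta_j$ on $W$. So $\xi_0=\xi$, and $\xi_1,\dots,\xi_4$ are the resolutions.

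The last fact we need concerns the Legendrian arc $d=W\cap\{t=0,\ \theta=0\}$.

\begin{lem}\label{twist}
Let $d'$ be a Legendrian arc in $(W,\eta_0)$ that agrees with $d$ near its ends and is smoothly isotopic to $d$ rel ends. Then the contact framing of $d'$ is at most that of $d$.
\end{lem}

\begin{proof}
Embed $W$ in the 3-torus with contact form $\alpha_0$ in which $s$ has period $4\pi$ and $t$ has period $4\epsilon$. Then $d$ extends to an $s$-circle, which has twisting $-2$. By Kanda \cite{Ka} this is the maximal twisting in its smooth isotopy class. Replacing $d$ with $d'$ gives the claim.
\end{proof}

\section{Sharp surfaces and resolutions.}

In this section we prove the implication $(3)\Rightarrow(1)$ of Theorem~\ref{criterion}. It follows from the next proposition, with $\mathcal C$ the isotopy class of $\xi$.

\begin{prop}\label{remove}
Let $\mathcal C$ be a set of tight contact structures on $M$. Suppose that every zigzag in a member of $\mathcal C$ has a resolution in $\mathcal C$. Then a surface that is sharp for one member of $\mathcal C$ is quasi-positive for some member of $\mathcal C$.
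\end{prop}

\begin{proof}
By Lemma~\ref{annuli} we may assume that $\Sigma$ is of type $k$ for some $\xi\in\mathcal C$, and it suffices to lower $k$ when $k>0$. Call a component of $\Sigma_+$ \emph{outer} if it is adjacent to the collar of $\partial\Sigma$. Since every component of $\Sigma$ has boundary, some interior annulus $A$ of $\Sigma_-$ is adjacent to an outer component $P_0$. Let $P$ be the component of $\Sigma_+$ on the other side of $A$. It may equal $P_0$.

{\bf Case 1:} $P$ has more than one boundary component. Enlarge $A$ by thin collars in $P_0$ and $P$ to an annulus $Z$. Every component of $\Sigma_+\setminus Z$ still has a dividing curve in its boundary. Hence $\Sigma_+\setminus Z$ carries a vector field of positive divergence that enters along $\partial Z$ and exits along the dividing curves. By flexibility we may assume that this vector field directs the characteristic foliation there, and that the foliation on $Z$ is that of the model annulus, given by $\sin s\,d\theta$. The foliation determines the germ of $\xi$, so there is a zigzag $W$ with $W\cap\Sigma=Z$.

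Choose a resolution $\xi_j\in\mathcal C$. Since $j\neq0$, exactly one chord of $\Gamma_j$ joins the top of $D$ to the bottom. So there is an embedded arc $\lambda\subset D$ that agrees with the $s$-axis near its two ends and crosses $\Gamma_j$ once, transversely. Replace $Z$ by $Z'=\lambda\times S^1$. The resulting surface $\Sigma'$ is smoothly isotopic to $\Sigma$.

With $\tau$ a parameter on $\lambda$, the contact form of $\xi_j$ restricts to $Z'$ as $u(\tau)\,d\theta+b(\tau)\,d\tau$. Here $u$ has a single zero $\tau_0$, at which $u'>0$. After multiplication by the positive function $(\tau-\tau_0)/u(\tau)$, this form has differential $d\tau\wedge d\theta>0$. So the foliation on $Z'$ is directed by a vector field of positive divergence. Its leaves exit along $\partial Z'$, and outside $Z'$ the foliation has not changed. Rescaling a vector field by a function that increases along the leaves only increases its divergence, so the vector fields inside and outside $Z'$ can be patched. Thus $\Sigma'$ is of type $k-1$ for $\xi_j$.

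{\bf Case 2:} $P$ has only one boundary component. Then $P$ is not a disk, since otherwise the core of $A$ could be realized as the boundary of an overtwisted disk. So $P$ contains a non-separating curve $e$, which we realize as a circle of positive tangencies. Near $e$ we have $\xi=\ker(dz+y\,d\theta)$ and $\Sigma=\{z=0\}$. Replace a short segment of the $y$-axis in the $(y,z)$-plane by an embedded arc that crosses $\{y=0\}$ three times. This is the usual folding isotopy. It creates one new negative annulus $A'$, parallel to $e$.

Now Case 1 applies to $A$. Once $A$ has been removed, the two sides of $A'$ lie in the same outer component, so Case 1 applies to $A'$ as well. The result is of type $k-1$.
\end{proof}

\section{Knots that detect a resolution.}

The goal of this section is to complete the proof of Theorem~\ref{criterion}. We need two lemmas. The first is contact geometric and the second is essentially topological. Throughout, $\xi$ is tight.

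\begin{lem}\label{detect}
For every zigzag $W$ in $(M,\xi)$ there is a connected sharp surface $\Sigma_0$ with the following property. If some quasi-positive surface is obtained from $\Sigma_0$ by adding disks and bands, then $\xi$ is isotopic to a resolution of $W$.
\end{lem}

\begin{lem}\label{force}
For every connected sharp surface $\Sigma_0$ there is a sharp surface $\Sigma$ with connected boundary that has the following property. Every Seifert surface for $\partial\Sigma$ that is homologous to $\Sigma$ and has the same Euler characteristic is isotopic to a surface obtained from $\Sigma_0$ by adding disks and bands.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Proposition~\ref{remove} gives $(3)\Rightarrow(1)$, and $(1)\Rightarrow(2)$ is clear. Assume (2) and let $W$ be a zigzag. Take $\Sigma_0$ from Lemma~\ref{detect} and then $\Sigma$ from Lemma~\ref{force}. By (2), the knot $\partial\Sigma$ bounds a quasi-positive surface $R$ homologous to $\Sigma$. Both surfaces are sharp, so $\chi(R)=\chi(\Sigma)$ by Lemma~\ref{minimal}. The two lemmas now show that $\xi$ is isotopic to a resolution of $W$.
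\end{proof}

\begin{proof}[Proof of Lemma~\ref{detect}]
Let $X$ be the closure of $M\setminus W$. It has convex boundary. By \cite[Theorem 1.1]{HKM1} there is a Legendrian graph $G_X\subset X$, meeting $\partial X$ only in univalent vertices on the dividing set, such that the complement in $X$ of a standard neighborhood of $G_X$ is a product disk decomposable handlebody. Such a handlebody has only one tight contact structure up to isotopy rel boundary. We may assume that the ends of $G_X$ differ from those of $d$.

Let $G_\partial\subset\partial W$ consist of the six circles of tangency and finitely many leaves of the characteristic foliation. We include at least two leaves in each of the six annuli, and we include the leaves through the ends of $d$ and of $G_X$. The graph $G_\partial$ cuts $\partial W$ into disks, which we call \emph{tiles}. Each tile meets the dividing set in a single arc, so its Legendrian boundary has twisting $-1$. Put $G=G_\partial\cup G_X$.

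Let $c$ and $c'$ be the circles $\{s=0\}$ and $\{s=2\pi\}$ in $Z$, along which $Z$ is positively tangent to $\xi$. Let $d_{\rm out}$ be the union of the two subarcs of $d$ on which $s\leq0$ or $s\geq2\pi$. Take a thin ribbon of the connected Legendrian graph $G\cup d_{\rm out}\cup c\cup c'$. For a small $\delta>0$ we can choose it to contain the parts of $Z$ where $0\leq s\leq\delta$ and $2\pi-\delta\leq s\leq2\pi$. Define $\Sigma_0$ to be the union of this ribbon and the annulus $Z\cap\{\delta\leq s\leq 2\pi-\delta\}$.

The only negative tangencies of $\Sigma_0$ form the circle $\{s=\pi\}$, and a small perturbation turns this circle into a closed leaf. So $\Sigma_0$ is sharp. It contains $G\cup d$, and every component of $\Sigma_0\setminus(G\cup d)$ meets $\partial\Sigma_0$. The planes of $\xi$ are tangent to $\Sigma_0$ along $G\cup d_{\rm out}$, and they make one full negative turn relative to $\Sigma_0$ along the rest of $d$.

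Suppose that a quasi-positive surface is obtained from $\Sigma_0$ by adding disks and bands. By Lemma~\ref{ribbons}(1) there is a contact structure $\xi'$, isotopic to $\xi$, that is positively tangent to $\Sigma_0$ along all of $G\cup d$. Then $\xi'=\xi$ along $G\cup d_{\rm out}$. The arc $d$ is Legendrian for both structures, and its framing from $\xi'$ is one greater than its framing from $\xi$. We now isotope $\xi'$ in three steps.

First, Moser's argument gives an isotopy, fixing $G\cup d_{\rm out}$ and supported near it, after which $\xi'=\xi$ on a neighborhood of $G\cup d_{\rm out}$. It carries $d$ to an arc $d'\subset W$ that agrees with $d$ near its ends.

Second, each tile has twisting $-1$ for $\xi'$. Since $\xi'$ is tight, the tile has a single dividing arc once it is made convex. By flexibility, an isotopy supported near the interiors of the tiles, and away from $G_X$ and $d'$, makes $\xi'=\xi$ near $\partial W$.

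Third, the two structures now agree near $\partial X\cup G_X$, and both are tight on the complementary handlebody in $X$. So an isotopy supported there makes $\xi'=\xi$ on $X$.

By Theorem~\ref{five}, $\xi'|_W$ is isotopic rel boundary to some $\eta_j$. It contains the Legendrian arc $d'$, whose contact framing exceeds that of $d$ in $\eta_0$. Lemma~\ref{twist} shows that $j\neq0$. Thus $\xi$ is isotopic to the resolution $\xi_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{force}]
{\bf Step 1:} \emph{The construction.} Use Lemma~\ref{ribbons}(2) to attach bands to $\Sigma_0$ along a system of tunnels. This gives a connected sharp surface $\Sigma_1$, with $\chi(\Sigma_1)<0$, such that the complement of a regular neighborhood $N$ of $\Sigma_1$ is a handlebody $H$. Let $\Delta\subset H$ be a small disk and put $L=\partial\Sigma_1\cup\partial\Delta$. Choose disjoint arcs $a_1,\dots,a_n$ with ends on $L$, which are otherwise disjoint from $\Sigma_1\cup\Delta$ and meet $N$ only in short end segments, such that
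\begin{itemize}
\item $\Delta$ and some of the arcs with both ends on $\partial\Delta$ form a spine of $H$,
\item at least two arcs join $\partial\Delta$ to $\partial\Sigma_1$, and
\item oriented band surgery on $L$ along all the arcs gives a knot.
\end{itemize}

Put $\chi_0=\chi(\Sigma_1)+1-n$. Choose a non-trivial knot $J\subset S^3$ whose exterior contains no connected essential surface with $\chi\geq\chi_0$. Such knots exist: there are knot exteriors with Heegaard splittings of arbitrarily large distance \cite{MMS}, and a connected essential surface $Q$ bounds this distance by $2-\chi(Q)$ \cite{Sch}.

Let $B_i=D^2\times[0,1]$ be disjoint neighborhoods of the $a_i$, each meeting $\Sigma_1\cup\Delta$ only in two short arcs of $L$ on its end disks. Tie $J$ into $a_i$ inside $B_i$, and attach a band along the knotted arc by Lemma~\ref{ribbons}(2). Doing this for all $i$ turns $\Sigma_1\cup\Delta$ into a sharp surface $\Sigma$ with $\chi(\Sigma)=\chi_0$. Its boundary is a knot $K$.

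Let $U_i\subset B_i$ be a tube around the $i$th band. The closure $E_i$ of $B_i\setminus U_i$ is a copy of the exterior of $J$. Let $\Delta_i$ be a meridian disk of $U_i$ that meets $K$ twice, and put $\mu_i=\partial\Delta_i\subset\partial E_i$.

{\bf Step 2:} \emph{The tori $\partial E_i$ are incompressible in $M\setminus K$.} The exterior of $\Sigma_1$ is $H$. The exterior of $\Sigma$ is obtained from $H$ by drilling out a graph, each component of which meets $\partial H$. So both exteriors are irreducible. Both surfaces are incompressible by Lemma~\ref{minimal}, and hence $M\setminus\partial\Sigma_1$ and $M\setminus K$ are irreducible.

We claim that $\mu_i$ is not null-homotopic in $M\setminus K$. Otherwise it would be null-homotopic in the exterior of $\Sigma$, because $\Sigma$ is incompressible. Together with $\Delta_i$, a null-homotopy would give a singular sphere in $H$ that meets the drilled graph once, in the $i$th edge. By our choice of arcs this edge lies on a relative 1-cycle of the graph in $(H,\partial H)$. This contradicts $H_2(H)=0$.

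The torus $\partial E_i$ is incompressible in $E_i$. If it compressed on the other side, it would either bound a solid torus of $M\setminus K$ on that side or lie in a ball in $M\setminus K$. The first is impossible because that side contains $K$, and the second contradicts the claim.

{\bf Step 3:} \emph{Every competitor contains the bands.} Let $R$ be a Seifert surface for $K$ that is homologous to $\Sigma$, with $\chi(R)=\chi_0$. It is incompressible. Isotope it to meet the tori $\partial E_i$ minimally. All curves of intersection are then essential in both surfaces. Any component of $R\cap E_i$ would be essential in $E_i$ and have $\chi\geq\chi_0$. By the choice of $J$, the surface $R$ is disjoint from every $E_i$.

Consequently $R\cap\Delta_i$ consists of one arc joining the two points of $K\cap\Delta_i$, and some circles. Circles that do not enclose the arc can be removed by disk exchanges. These are realized by isotopies, and they keep $R$ off the $E_j$. Let $k$ be the total number of remaining circles.

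Cut $R$ open along all the $\Delta_i$, and cap the $2k$ new boundary circles with parallel copies of subdisks of the $\Delta_i$. Retracting the halves of the bands identifies the result with a surface $R'$ that has boundary $L$ and is homologous to $\Sigma_1\cup\Delta$. We have
\[
\chi(R')=\chi_0+n+2k=\chi(\Sigma_1\cup\Delta)+2k .
\]
Sphere components of $R'$ are null-homologous, since $M\setminus\partial\Sigma_1$ is irreducible. As $\Sigma_1\cup\Delta$ is sharp, Lemma~\ref{minimal} shows that $R'$ has at least $k$ of them.

A sphere containing no cap would be a closed component of $R$. A sphere containing just one cap would give a null-homotopy of some $\mu_i$ in $M\setminus K$. So each sphere contains at least two caps, and therefore all $2k$ caps lie on spheres. If $k>0$, these spheres reassemble into closed components of $R$, which is impossible. Hence $k=0$.

Thus $R$ meets each $\Delta_i$ in a single arc. Such an arc is unique up to isotopy, so we may assume that $R=\Sigma$ near $\Delta_i$. Stretching a neighborhood of $\Delta_i$ over the whole tube $U_i$, we arrange that $R\cap B_i$ is exactly the $i$th band.

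{\bf Step 4:} \emph{What remains is $\Sigma_1$ and a disk.} Remove the $n$ bands from $R$. This leaves a Seifert surface $R_1$ for $L$ that is homologous to $\Sigma_1\cup\Delta$ and has the same Euler characteristic, so it is incompressible. It misses the interiors of the balls $B_i$, and hence the interiors of the original unknotted arcs $a_i$.

Homologous Seifert surfaces induce the same framing on their boundary. So a curve in $R_1$ parallel to $\partial\Delta$ is null-homotopic in $M\setminus L$, and the component of $R_1$ containing $\partial\Delta$ is a disk. Let $R_2$ be the union of the other components. It is a Seifert surface for $\partial\Sigma_1$, homologous to $\Sigma_1$, with $\chi(R_2)=\chi(\Sigma_1)$. In particular it is incompressible in $M\setminus\partial\Sigma_1$.

Disk exchanges, realized by isotopies in $M\setminus\partial\Sigma_1$, remove the circles of $R_2\cap\Delta$ and create no intersections with the $a_i$. Then $R_2$ misses a spine of $H$, and it can be pushed into the interior of $N$.

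The exterior of $\partial\Sigma_1$ in $N$ is the union of a product $\Sigma_1\times I$ and one copy of $T^2\times I$ for each component of $\partial\Sigma_1$, glued along the annuli $\partial\Sigma_1\times I$. Isotope $R_2$ to meet these annuli minimally. Its pieces in $\Sigma_1\times I$ are then horizontal copies of $\Sigma_1$ \cite[Proposition 3.1]{Wa}, and its other pieces are annuli. Since $\chi(R_2)=\chi(\Sigma_1)<0$, there is exactly one horizontal piece, and the annuli join its boundary to $\partial\Sigma_1$. So $R_2$ is isotopic to $\Sigma_1$.

The surface $R$ is obtained from $R_2$ by adding a disk and bands, and $\Sigma_1$ is obtained from $\Sigma_0$ by adding bands. This proves the lemma.
\end{proof}

\section{Contact invariants and examples.}

In this section we prove Theorem~\ref{main}, Theorem~\ref{survives} and Corollary~\ref{indep}. We use $\Z/2$ coefficients and the following properties of $c^+$, see \cite{OS,Pl}, and \cite{HT} for naturality. The element $c^+(\xi)\in HF^+(-M)$ depends only on the isotopy class of $\xi$. It vanishes if $\xi$ is overtwisted and is non-zero if $\xi$ is Stein fillable. If $(Y,\zeta)$ is obtained from $(M,\xi)$ by Legendrian surgery, then the map $HF^+(-Y)\to HF^+(-M)$ induced by the smooth surgery cobordism sends $c^+(\zeta)$ to $c^+(\xi)$.

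\begin{lem}[Honda, Kazez and Mati\'c, \cite{HKM2}]\label{relation}
For every zigzag we have $c^+(\xi_0)=c^+(\xi_1)+c^+(\xi_2)$.
\end{lem}

\begin{proof}
The diagrams $\Gamma_0,\Gamma_1,\Gamma_2$ are the three rotations of a system of three parallel chords. By \cite[Section 7]{HKM2}, the contact classes of $\eta_0,\eta_1,\eta_2$ sum to zero in the sutured Floer homology of $W$. Remove a Darboux ball from $M\setminus W$. The gluing map of \cite[Theorem 1.1]{HKM2}, defined by the contact structure outside $W$, is linear and sends the class of $\eta_j$ to the class of $\xi_j$ in $\widehat{HF}(-M)$. Now pass to $HF^+(-M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{survives}]
Let $\mathcal C$ be the set of contact structures on $M$ with $c^+\neq0$. They are all tight. By Lemma~\ref{relation}, every zigzag in one of them has a resolution in $\mathcal C$. Apply Proposition~\ref{remove}.
\end{proof}

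\begin{proof}[Proof of Corollary~\ref{indep}]
Suppose that $c^+(\xi)\neq0$ and that, for some zigzag, neither $\xi_1$ nor $\xi_2$ is isotopic to $\xi$. Then Lemma~\ref{relation} expresses $c^+(\xi)$ as a sum of invariants of other isotopy classes, contrary to the hypothesis. So condition (3) holds.

The tight contact structures on a lens space are Stein fillable, and non-isotopic ones are not homotopic as plane fields \cite{Gi00,Ho1}. Their invariants therefore lie in different homogeneous summands. The manifold $\#_nS^1\times S^2$ has a unique tight contact structure \cite{El,Co}, and it is Stein fillable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We begin with $T^3=(\R/2\pi\Z)^3$ and its standard structure $\xi=\ker\alpha_0$. Put
\[
f(s)=\frac s2-\frac{\sin 2s}4,\qquad g(s)=\frac{\cos 2s}4 .
\]
Since $f'\cos s+g'\sin s=0$, the map $(s,t,\theta)\mapsto(s,t+f(s),\theta+g(s))$ preserves $\alpha_0$. Since $f(s+2\pi)=f(s)+\pi$, it embeds $W$, with $\epsilon=1$, in $T^3$. This zigzag is invariant under translation in $\theta$, and so are its resolutions.

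We view $D$ as a disk in the base torus $T^2$. For an invariant contact structure, the points over which $\partial_\theta$ is Legendrian form a multicurve in $T^2$. For $\xi$ this multicurve is $\{s=0\}\cup\{s=\pi\}$. Its part outside $D$ consists of three arcs, which join $p_0$ to $q_2$, $p_2$ to $q_0$, and $p_1$ to $q_1$. The multicurve of $\xi_j$ is the union of these arcs with $\Gamma_j$.

For $j=1,2$ this union has two components, each going once around the $s$-direction. So it is a pair of parallel essential curves. An invariant contact structure is determined up to isotopy by its signed multicurve \cite{Gi01}. Hence $\xi_1$ and $\xi_2$ are contactomorphic to $\xi$, and all three have non-zero invariant. By Lemma~\ref{relation}, neither $c^+(\xi_1)$ nor $c^+(\xi_2)$ equals $c^+(\xi)$.

For $j=3,4$ the union is connected. It separates $T^2$, so it bounds a disk. The Euler class of $\xi_j$ then evaluates to $\pm2$ on a horizontal torus, and $\xi_j$ is overtwisted \cite{El}. We conclude that
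\begin{equation}\label{distinct}
c^+(\xi_j)\neq c^+(\xi)\qquad\text{for } j=1,2,3,4 .
\end{equation}
So condition (3) of Theorem~\ref{criterion} fails for $(T^3,\xi)$, and therefore so does condition (2).

Now choose a three-component link $\Lambda\subset T^3$ whose components represent a basis of $H_1(T^3)$. By Myers \cite{My} we may assume, after a homotopy, that its complement is hyperbolic. The meridians of $\Lambda$ are null-homologous in its exterior, because each has a dual surface that meets the other components algebraically zero times. It follows that every integral surgery on $\Lambda$ is an integer homology sphere.

Isotope $\Lambda$ off the solid torus $W$, and make it Legendrian in $T^3\setminus W$. By stabilizing we can make its contact framings arbitrarily negative. By Thurston's hyperbolic Dehn surgery theorem, Legendrian surgery on $\Lambda$ then yields infinitely many different hyperbolic homology spheres $Y$. Each comes with a Stein fillable contact structure $\zeta$.

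The solid torus $W$ survives as a zigzag in $(Y,\zeta)$. Its resolution $\zeta_j$ is obtained from $\xi_j$ by Legendrian surgery on the same link with the same framings. So a single map $HF^+(-Y)\to HF^+(-T^3)$ sends $c^+(\zeta)$ to $c^+(\xi)$ and each $c^+(\zeta_j)$ to $c^+(\xi_j)$. By \eqref{distinct}, no $\zeta_j$ is isotopic to $\zeta$. Theorem~\ref{criterion} now gives a knot $K\subset Y$ that realizes the Bennequin bound and is not strongly quasi-positive. A sharp surface for $K$ has minimal genus by Lemma~\ref{minimal}, so the bound it realizes is $2g(K)-1$.
\end{proof}

\end{document}
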